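\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib,booktabs}
\usepackage[title]{appendix}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\im}{\operatorname{im}}

\begin{document}

\title{\bf Spanning Universality of Random Hypergraphs\\ at the Optimal Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random $r$-uniform hypergraph on $n$ vertices is universal if it contains, simultaneously, every $r$-uniform hypergraph on $n$ vertices with maximum degree at most $\Delta$. Parczyk and Person showed that edge probability $n^{-1/\Delta+o(1)}$ suffices, leaving a gap of a factor of about $r$ in the exponent. We close this gap for all $r$ and $\Delta$. The threshold is $n^{-1/m+o(1)}$, where $m$ is the largest value of $e(F)/(v(F)-1)$ among hypergraphs $F$ obeying the degree bound. For almost-spanning hypergraphs we determine the threshold up to a constant factor. Our upper bound applies to any bounded-degree family of given density, and it counts the copies of every member up to a factor $\exp(o(n))$. The proof writes the number of embeddings as a signed sum and shows by induction that this sum is positive. As an application, a random $2$-complex with face probability $n^{-1/2+\varepsilon}$ contains all spanning triangulated spheres of bounded degree.
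\end{abstract}

\section{Introduction}

Universality is a strong form of containment in which one host must contain all members of a family at once. For random hosts, the most studied family is that of all spanning structures of bounded degree. Examples of this work for graphs include \citet{alon2000}, \citet{dellamonica2015}, \citet{conlon2017}, \citet{ferber2018}, and \citet{ferber2019}. The problem for $r$-uniform hypergraphs was taken up by \citet{parczyk2016}, who proved universality for maximum degree $\Delta$ when the edge probability $p$ is well above $(\log n/n)^{1/\Delta}$. The lower bound from clique factors has an exponent close to $r/\Delta$. To our knowledge, the exponent $1/\Delta$ has not been improved for $r\ge3$, and the correct exponent has remained open.

We determine this exponent for every $r$ and $\Delta$. At the polynomial scale, the only obstruction is the need to contain linearly many copies of the densest small hypergraph permitted by the degree bound. For instance, for $3$-uniform hypergraphs of maximum degree $3$, the threshold is $n^{-3/4+o(1)}$, whereas the earlier bound is $n^{-1/3+o(1)}$.

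The result has three further features. First, it adapts to the family: the exponent depends only on the density of the members, and the degree bound may be any constant. Second, it is quantitative, since every member appears roughly as often as its expectation predicts. Third, the factor $n^{o(1)}$ can be replaced by a constant for hypergraphs in which a positive fraction of the vertices avoid the densest subhypergraphs. This gives the exact order of the almost-spanning threshold. We do not determine the lower-order factor in the fully spanning threshold.

Section~\ref{sec:existing} describes the earlier bounds in a single notation and explains where they stop. Section~\ref{sec:thresholds} states the universality theorems. Section~\ref{sec:blocks} presents the counting theorem behind them and outlines its proof, and Section~\ref{sec:applications} gives two applications. Complete proofs are in the appendices.

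\section{Existing Results on Spanning Subhypergraphs}
\label{sec:existing}

An $r$-graph $H$ is identified with its set of edges, each of which is a set of $r\ge2$ vertices. The degree of a vertex is the number of edges containing it. We write $e(H)$ for the number of edges and $e_H(U)$ for the number of edges inside a vertex set $U$. The random $r$-graph $G_r(n,p)$ on $[n]=\{1,\ldots,n\}$ includes each $r$-set independently with probability $p$. An event holds \textit{with high probability} if its probability tends to $1$. All parameters other than $n$ and $p$ are fixed.

Let $\F(n,\Delta)$ be the family of $r$-graphs on $[n]$ with maximum degree at most $\Delta$. For $m>0$, let $\F(n,\Delta,m)$ consist of those members for which
\begin{equation}\label{eq:density}
e_H(U)\le m(|U|-1)\qquad\text{for every nonempty } U\subseteq[n].
\end{equation}
An $r$-graph is \textit{universal} for a family if it contains a copy of each member.

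\subsection{Embedding All Members}

\citet{dellamonica2015} proved that $G_2(n,p)$ is universal for $\F(n,\Delta)$ when $\Delta\ge3$ and $p\ge C(\log n/n)^{1/\Delta}$, and \citet{parczyk2016} obtained the same exponent for all $r$. This exponent is natural for arguments that place vertices one at a time, because a vertex that completes $\Delta$ edges has about $np^\Delta$ possible images.

For graphs, the exponent was improved to $1/(\Delta-1)$ in the almost-spanning case by \citet{conlon2017} and to $1/(\Delta-1/2)$ in the spanning case by \citet{ferber2018}. \citet{ferber2019} found the threshold for $\Delta=2$ and conjectured that in general it is the threshold for a $K_{\Delta+1}$-factor, whose exponent is $2/(\Delta+1)$.

\subsection{Embedding One Member}

Much more is known when $H$ is fixed in advance. The second moment method of \citet{riordan2000} was extended to hypergraphs by \citet{parczyk2016}, and factors were treated by \citet{johansson2008}. The theorem of \citet{frankston2021} implies that any one $H\in\F(n,\Delta,m)$ appears when $p\ge Cn^{-1/m}\log n$; see \citet{kelly2024}.

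These results do not give universality. Repeating the last one on independent layers bounds the failure probability at $p=n^{-1/m+\varepsilon}$ by roughly $\exp(-n^\varepsilon)$, while the family may have $n^{\Theta(n)}$ nonisomorphic members.

\section{Universality Thresholds}
\label{sec:thresholds}

Our interest is in $r\ge3$, although the statements also hold for graphs. They are proved in Appendix~\ref{apx:proofs}.

\subsection{Families of Bounded Density}

An \textit{embedding} of $H$ in $G$ is a bijection of $[n]$ that sends every edge of $H$ to an edge of $G$.

\newcommand{\TheoremOne}{Fix $r\ge2$, $\Delta\ge1$, and $m,\varepsilon,\gamma>0$, and let $n^{-1/m+\varepsilon}\le p\le1$. With probability $1-n^{-\omega(1)}$, for every $H\in\F(n,\Delta,m)$ the number of embeddings of $H$ in $G_r(n,p)$ lies between $\exp(-\gamma n)\,n!\,p^{e(H)}$ and $\exp(\gamma n)\,n!\,p^{e(H)}$. In particular, $G_r(n,p)$ is universal for $\F(n,\Delta,m)$.}
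\begin{theorem}\label{thm:density}\TheoremOne\end{theorem}

The factor $n^\varepsilon$ can often be removed. Call a vertex set $U$ \textit{tight} if $|U|\ge2$ and equality holds in (\ref{eq:density}).

\newcommand{\TheoremTwo}{Fix $r\ge2$, $\Delta\ge1$, $m>\Delta/r$, and $\varepsilon\in(0,1)$. There is a constant $C$ such that, if $p\ge Cn^{-1/m}$, then with high probability $G_r(n,p)$ contains every $H\in\F(n,\Delta,m)$ that has at least $\varepsilon n$ vertices lying in no tight set.}
\begin{theorem}\label{thm:constant}\TheoremTwo\end{theorem}

\noindent The hypergraphs in Theorem~\ref{thm:constant} may be spanning and connected, yet no logarithm is needed.

\subsection{Families of Bounded Degree}

A degree bound implies a density bound. Define
\begin{equation}\label{eq:m}
m(r,\Delta)=\max_{v\ge r}\ \frac{\min\left\{\binom vr,\ \lfloor\Delta v/r\rfloor\right\}}{v-1}.
\end{equation}
The ratio tends to $\Delta/r$ and exceeds $\Delta/r$ when $v$ is a large multiple of $r$. Hence the maximum exists and $m(r,\Delta)>\Delta/r$.

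\newcommand{\TheoremThree}{Fix $r\ge2$, $\Delta\ge1$, and $\varepsilon\in(0,1)$, and let $m=m(r,\Delta)$. There is a constant $C$ such that, with high probability:
\begin{enumerate}[a)]
\item if $p\ge n^{-1/m+\varepsilon}$, then $G_r(n,p)$ is universal for $\F(n,\Delta)$;
\item if $p\ge Cn^{-1/m}$, then $G_r(n,p)$ is universal for $\F(\lfloor(1-\varepsilon)n\rfloor,\Delta)$;
\item if $p=o(n^{-1/m})$, then $G_r(n,p)$ is universal for neither family.
\end{enumerate}}
\begin{theorem}\label{thm:degree}\TheoremThree\end{theorem}

\noindent Thus the spanning threshold is $n^{-1/m+o(1)}$ and the almost-spanning threshold has order exactly $n^{-1/m}$. If $\Delta=\binom{t-1}{r-1}$, the maximum in (\ref{eq:m}) is attained by the complete $r$-graph on $t$ vertices, and
\[
\frac1m=\frac r\Delta\left(1-\frac1t\right).
\]
For other degrees the extremal hypergraph need not be complete. Table~\ref{tab:exponents} gives some values.

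\begin{table}[t]
\centering
\caption{Exponents $\alpha$ for which $p=n^{-\alpha+o(1)}$ gives spanning universality when $r=3$. Larger values correspond to sparser hosts. The last row is best possible.}
\label{tab:exponents}
\begin{tabular}{lcccccc}
\toprule
\textbf{Maximum degree} $\Delta$ & 2 & 3 & 4 & 5 & 6 & 10\\
\midrule
\citet{parczyk2016} & $1/2$ & $1/3$ & $1/4$ & $1/5$ & $1/6$ & $1/10$\\
Theorem~\ref{thm:degree} & $5/4$ & $3/4$ & $5/8$ & $1/2$ & $2/5$ & $1/4$\\
\bottomrule
\end{tabular}
\end{table}

\section{Counting Block Allocations}
\label{sec:blocks}

\subsection{Blocks and Allocations}

All three theorems follow from one statement in which small groups of vertices move together. A \textit{block system} $\B$ is a partition of $[n]$ into ordered blocks of size at most $b$. Each block has one of $k$ types, blocks of the same type have the same size, and there are $n_i\ge\theta n$ blocks of type $i$.

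An \textit{allocation} of a set $V\subseteq\B$ is a type-preserving injection $\varphi:V\to\B$. It acts on vertices by sending the $j$th vertex of a block to the $j$th vertex of its image. We write $\im\varphi$ for its set of image blocks, and $\varphi\supseteq\psi$ if $\varphi$ extends $\psi$.

For a set $T$ of edges, let $B(T)$ be the set of blocks that it meets, and let $v(T)=|B(T)|$. Two edges are adjacent if they meet a common block. Connectedness and components refer to this adjacency, and connected sets are nonempty.

\begin{definition}
Given $p$ and $\delta>0$, an $r$-graph $H$ on $[n]$ is admissible if its maximum degree is at most $\Delta$ and every connected $J\subseteq H$ satisfies
\begin{equation}\label{eq:admissible}
n^{v(J)-1}p^{e(J)}\ge n^{3\delta e(J)}.
\end{equation}
\end{definition}

Let $G=G_r(n,p)$. Define $Z(H)$ to be $p^{-e(H)}$ times the fraction of allocations $\varphi$ of $\B$ for which $\varphi(H)\subseteq G$. Note that $Z(H)$ has expectation $1$.

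\newcommand{\TheoremFour}{Fix $r,\Delta,b,k$ and $\theta,\delta,\gamma>0$. Uniformly over block systems and $p\in(0,1]$, with probability $1-n^{-\omega(1)}$ every admissible $H$ satisfies
\[\exp(-\gamma n)\le Z(H)\le\exp(\gamma n).\]}
\begin{theorem}\label{thm:blocks}\TheoremFour\end{theorem}

\subsection{A Signed Expansion}
\label{sec:expansion}

For an $r$-set $f$, let $\xi_f=p^{-1}\mathrm{I}\{f\in G\}-1$, and write $\xi(\varphi T)=\prod_{f\in T}\xi_{\varphi(f)}$. Expanding $\prod_{f\in H}(1+\xi_{\varphi(f)})$, as in the orthogonal decompositions of \citet{janson1994}, gives
\[
Z(H)=\sum_{T\subseteq H}\ \prod_{i=1}^k\frac{(n_i-v_i(T))!}{n_i!}\ \sum_\varphi\xi(\varphi T).
\]
Here $v_i(T)$ counts the blocks of type $i$ in $B(T)$, and $\varphi$ ranges over allocations of $B(T)$. The empty set contributes $1$. The inner sum depends only on $T$, so a union bound for terms with $e$ edges involves $n^{O(e)}$ events, however large the family of $H$ may be.

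The factorials can be removed by an integral, a familiar device for matching polynomials \citep{godsil1981}. For positive $s_1,\ldots,s_k$ and sets $A,S\subseteq\B$, define
\begin{equation}\label{eq:a}
w(T,\varphi)=\xi(\varphi T)\prod_{i=1}^ks_i^{-v_i(T)},
\qquad
a(A,S)=\sum_{\substack{T\subseteq H\\B(T)\subseteq A}}\ \sum_{\varphi:\,S\subseteq\im\varphi}w(T,\varphi),
\end{equation}
and put $\Xi(A)=a(A,\emptyset)$. If the $s_i$ are independent $\text{Gamma}(n_i+1,1)$ variables, then $\E s_i^{-v}=(n_i-v)!/n_i!$ for $0\le v\le n_i$. Consequently
\begin{equation}\label{eq:gamma}
Z(H)=\E_s\,\Xi(\B).
\end{equation}

The weight $w$ is multiplicative over components, so $\Xi$ is a polymer partition function with signed weights. We study it through recursions of Kirkwood--Salsburg type \citep{gruber1971} and an induction on ratios \citep{dobrushin1996}. The usual criteria require the absolute weights to be small, and ours are not. We therefore strengthen the induction by proving $|a(A,S)|\le\eta^{|S|}\Xi(A)$ for a small constant $\eta$.

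Three observations make this possible. For large $S$, the bound follows directly from a moment estimate. For small $S$, we may expand at any element of $S$, and we choose one that interacts little with the others. After this choice, only one term of the recursion is not small. It moves a single element of $S$ according to a matrix of small operator norm, so it becomes negligible after a bounded number of iterations.

\section{Applications}
\label{sec:applications}

\subsection{Triangulated Spheres}

View $G_3(n,p)$ as the set of faces of a random $2$-complex. \citet{luria2019} showed that some spanning triangulated sphere appears at a sharp threshold of order $n^{-1/2}$. In any triangulated sphere, a set of $u\ge3$ vertices spans at most $3u-6$ sides, and hence at most $2u-4$ triangles. Thus (\ref{eq:density}) holds with $m=2$.

By Theorem~\ref{thm:density}, for $p\ge n^{-1/2+\varepsilon}$ the complex contains, with high probability, \textit{all} $n$-vertex triangulated spheres of maximum degree at most $\Delta$. The exponent is optimal even for a single sphere, since $n!\,p^{2n-4}\to0$ when $p\le n^{-1/2}$.

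\subsection{Degenerate Hypergraphs}

An $r$-graph is $d$-degenerate if its vertices can be ordered so that each is the last vertex of at most $d$ edges. Such an $r$-graph satisfies (\ref{eq:density}) with $m=d$. Hence $p\ge n^{-1/d+\varepsilon}$ gives universality for the spanning $d$-degenerate $r$-graphs of maximum degree at most $\Delta$, for any fixed $\Delta$.

\section{Discussion}

We found the exponent of the spanning universality threshold for bounded-degree hypergraphs, and the order of the almost-spanning threshold. The remaining gap concerns hypergraphs in which almost every vertex lies in a tight set. There a constant factor cannot suffice in general: when $\Delta=\binom{t-1}{r-1}$ and $t$ divides $n$, covering every vertex by a $t$-clique requires an additional factor $(\log n)^{1/\binom tr}$ \citep{johansson2008}. It is natural to expect that this factor also suffices, but our bounded iteration needs polynomial room and does not prove it. The argument also gives no efficient way to find the embeddings.

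\begin{thebibliography}{99}

\bibitem[Alon et~al.(2000)]{alon2000}
Alon, N., M. Capalbo, Y. Kohayakawa, V. R\"odl, A. Ruci\'nski, and E. Szemer\'edi (2000). Universality and tolerance. In \textit{41st Annual Symposium on Foundations of Computer Science}, 14--21.

\bibitem[Conlon et~al.(2017)]{conlon2017}
Conlon, D., A. Ferber, R. Nenadov, and N. \v{S}kori\'c (2017). Almost-spanning universality in random graphs. \textit{Random Structures \& Algorithms 50}, 380--393.

\bibitem[Dellamonica et~al.(2015)]{dellamonica2015}
Dellamonica, D., Y. Kohayakawa, V. R\"odl, and A. Ruci\'nski (2015). An improved upper bound on the density of universal random graphs. \textit{Random Structures \& Algorithms 46}, 274--299.

\bibitem[Dobrushin(1996)]{dobrushin1996}
Dobrushin, R. L. (1996). Estimates of semi-invariants for the Ising model at low temperatures. \textit{American Mathematical Society Translations, Series 2, 177}, 59--81.

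\bibitem[Ferber et~al.(2019)]{ferber2019}
Ferber, A., G. Kronenberg, and K. Luh (2019). Optimal threshold for a random graph to be 2-universal. \textit{Transactions of the American Mathematical Society 372}, 4239--4262.

\bibitem[Ferber et~al.(2017)]{ferber2017}
Ferber, A., K. Luh, and O. Nguyen (2017). Embedding large graphs into a random graph. \textit{Bulletin of the London Mathematical Society 49}, 784--797.

\bibitem[Ferber and Nenadov(2018)]{ferber2018}
Ferber, A. and R. Nenadov (2018). Spanning universality in random graphs. \textit{Random Structures \& Algorithms 53}, 604--637.

\bibitem[Frankston et~al.(2021)]{frankston2021}
Frankston, K., J. Kahn, B. Narayanan, and J. Park (2021). Thresholds versus fractional expectation-thresholds. \textit{Annals of Mathematics 194}, 475--495.

\bibitem[Godsil(1981)]{godsil1981}
Godsil, C. D. (1981). Hermite polynomials and a duality relation for matchings polynomials. \textit{Combinatorica 1}, 257--262.

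\bibitem[Gruber and Kunz(1971)]{gruber1971}
Gruber, C. and H. Kunz (1971). General properties of polymer systems. \textit{Communications in Mathematical Physics 22}, 133--161.

\bibitem[Janson(1994)]{janson1994}
Janson, S. (1994). Orthogonal decompositions and functional limit theorems for random graph statistics. \textit{Memoirs of the American Mathematical Society 111}(534).

\bibitem[Janson et~al.(2000)]{janson2000}
Janson, S., T. {\L}uczak, and A. Ruci\'nski (2000). \textit{Random Graphs}. Wiley.

\bibitem[Johansson et~al.(2008)]{johansson2008}
Johansson, A., J. Kahn, and V. Vu (2008). Factors in random graphs. \textit{Random Structures \& Algorithms 33}, 1--28.

\bibitem[Kelly et~al.(2024)]{kelly2024}
Kelly, T., A. M\"uyesser, and A. Pokrovskiy (2024). Optimal spread for spanning subgraphs of Dirac hypergraphs. \textit{Journal of Combinatorial Theory, Series B 169}, 507--541.

\bibitem[Luria and Tessler(2019)]{luria2019}
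Luria, Z. and R. J. Tessler (2019). A sharp threshold for spanning 2-spheres in random 2-complexes. \textit{Proceedings of the London Mathematical Society 119}, 733--780.

\bibitem[Parczyk and Person(2016)]{parczyk2016}
Parczyk, O. and Y. Person (2016). Spanning structures and universality in sparse hypergraphs. \textit{Random Structures \& Algorithms 49}, 819--844.

\bibitem[Riordan(2000)]{riordan2000}
Riordan, O. (2000). Spanning subgraphs of random graphs. \textit{Combinatorics, Probability and Computing 9}, 125--148.

\bibitem[Ruci\'nski(1992)]{rucinski1992}
Ruci\'nski, A. (1992). Matching and covering the vertices of a random graph by copies of a given graph. \textit{Discrete Mathematics 105}, 185--197.

\end{thebibliography}

\newpage
\begin{appendices}

\section{Moment Estimates}
\label{apx:moments}

We work in the setting of Theorem~\ref{thm:blocks}, with $n$ large in terms of the fixed parameters. Put
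\[
\Lambda=rb\Delta,\qquad d=\lceil1/\delta\rceil,\qquad D=(\Lambda+1)^{2d},\qquad q=2\lceil\log^2n\rceil.
\]
Subsets of admissible $r$-graphs are admissible, and $v(T)\le re(T)$. Each block meets at most $b\Delta$ edges of $H$, and each edge is adjacent to at most $\Lambda$ others. The standard count of connected sets in a bounded-degree graph therefore gives
\begin{equation}\label{eq:animals}
\#\{C\subseteq H\text{ connected}:\ e(C)=e,\ u\in B(C)\}\le(3\Lambda)^e
\end{equation}
for every block $u$. Two blocks are neighbors if an edge of $H$ meets both, and distances between blocks refer to this relation.

A set $R$ of blocks is \textit{scattered} for $T$ if $|R\cap B(J)|-1\le\delta e(J)$ for every connected $J\subseteq T$. Sets with at most one element are always scattered.

\begin{lemma}\label{lem:scatter}
Let $H$ have maximum degree at most $\Delta$, and let its vertices be partitioned into blocks of size at most $b$. Every set $I$ of blocks has a subset of size at least $|I|/D$ whose members are at pairwise distance greater than $2d$. Any set with this distance property is scattered for every $T\subseteq H$.
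\end{lemma}

\noindent{\bf Proof:} A ball of radius $2d$ has at most $D$ blocks, so the subset can be chosen greedily. Suppose that a connected $J$ meets $\rho\ge2$ of its members. From each of these, take the first $d$ edges of a shortest path in $J$ to another. These edge sets lie in disjoint balls of radius $d$, so $e(J)\ge\rho d\ge\rho/\delta$. \qed

\begin{lemma}\label{lem:overlap}
Let $T$ be admissible, let $B(T)\subseteq V\subseteq\B$, let $R\subseteq V$ be scattered for $T$, and let $\psi$ be an allocation of $R$. Let $U$ be an $r$-graph on $[n]$ of maximum degree at most $q\Delta$, and put $\lambda=n^\delta/p$. Then, summing over allocations of $V$,
\[
\sum_{\varphi\supseteq\psi}\lambda^{|\varphi(T)\cap U|}\le2^{e(T)}n^{|V|-|R|}.
\]
\end{lemma}

\noindent{\bf Proof:} The sum is at most $\sum_{J\subseteq T}\lambda^{e(J)}N_J$, where $N_J$ counts the $\varphi\supseteq\psi$ with $\varphi(J)\subseteq U$. Consider a component $J'$ of $J$, and let $\rho(J')=|R\cap B(J')|$. Allocate its blocks sequentially, starting in $R$ if possible, so that each later block shares an edge of $J'$ with an earlier one. The first block has at most $n$ possible images, or one if $\rho(J')\ge1$. Each later block has at most $q\Lambda$. Blocks outside $B(J)\cup R$ have at most $n$ images each. Hence
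\[
N_J\le n^{|V|-|R|}\prod_{J'}(q\Lambda)^{v(J')}\,n^{-(v(J')-1)+\max\{\rho(J')-1,\,0\}}.
\]
By (\ref{eq:admissible}) and the definition of a scattered set,
\[
\lambda^{e(J)}N_J\le n^{|V|-|R|}\big((q\Lambda)^rn^{-\delta}\big)^{e(J)}\le n^{|V|-|R|}.
\]
There are $2^{e(T)}$ choices of $J$. \qed

\begin{lemma}\label{lem:good}
With probability $1-n^{-\omega(1)}$, the following hold for every nonempty admissible $T$, where $v=v(T)$ and $e=e(T)$. In a)--c), $\varphi$ ranges over allocations of $B(T)$.
\begin{enumerate}[a)]
\item For every allocation $\psi$ of a nonempty $R\subseteq B(T)$,
\[\Big|\sum_{\varphi\supseteq\psi}\xi(\varphi T)\Big|\le n^{v-1-\delta e/4}.\]
\item For every $S\subseteq\B$,
\[\Big|\sum_{\varphi:\,S\subseteq\im\varphi}\xi(\varphi T)\Big|\le n^{v-\delta e/4}.\]
\item For every allocation $\psi$ of a set $R\subseteq B(T)$ that is scattered for $T$,
\[\sum_{\varphi\supseteq\psi}|\xi(\varphi T)|\le8^en^{v-|R|}.\]
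\item Let $u,u'$ be distinct blocks and $V=B(T)\cup\{u,u'\}$. Let $M(y,z)$ be the sum of $\xi(\varphi T)$ over allocations of $V$ with $\varphi(u)=y$ and $\varphi(u')=z$. Then the Euclidean operator norm satisfies $\|M\|\le n^{|V|-1-\delta e/4}$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof:} The variables $\xi_f$ are independent, with $\E\xi_f=0$, $\E|\xi_f|\le2$, and $\E|\xi_f|^j\le p^{1-j}$ for $j\ge2$. Given allocations $\varphi_1,\ldots,\varphi_q$, put
\[
o_i=\Big|\varphi_i(T)\cap\bigcup_{l<i}\varphi_l(T)\Big|.
\]
An $r$-set used $j\ge1$ times contributes $j-1$ to $\sum_io_i$. The expectation of $\prod_i\xi(\varphi_iT)$ vanishes unless every used $r$-set is used at least twice, and in that case $\sum_io_i\ge qe/2$. Therefore
\begin{equation}\label{eq:moments}
\Big|\E\prod_{i=1}^q\xi(\varphi_iT)\Big|\le n^{-\delta qe/2}\prod_{i=1}^q\lambda^{o_i},
\qquad
\E\prod_{i=1}^q|\xi(\varphi_iT)|\le2^{qe}\prod_{i=1}^q\lambda^{o_i}.
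\end{equation}
We sum these bounds over $\varphi_q,\varphi_{q-1},\ldots,\varphi_1$ in turn, applying Lemma~\ref{lem:overlap} with $U=\bigcup_{l<i}\varphi_l(T)$. The bounds are nonnegative, so constraints on the allocations may be dropped.

For {\bf part a)}, keep the constraint on just one block of $R$. The $q$th moment of the sum is then at most $(2^en^{v-1-\delta e/2})^q$.

For {\bf part b)}, drop all constraints to obtain $(2^en^{v-\delta e/2})^q$.

For {\bf part c)}, the second inequality in (\ref{eq:moments}) gives $(4^en^{v-|R|})^q$.

For {\bf part d)}, use $\|M\|^q\le\operatorname{tr}\big((MM^{\mathsf T})^{q/2}\big)$. The trace is a sum over sequences with $\varphi_2(u')=\varphi_1(u')$, $\varphi_3(u)=\varphi_2(u)$, and so on. Once $\varphi_1(u)$ is chosen, each allocation has the image of one block prescribed. Dropping the constraint that closes the cycle gives
\[\E\|M\|^q\le n\,(2^en^{|V|-1-\delta e/2})^q.\]

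By Markov's inequality, each individual assertion fails with probability at most $n2^{-qe}$. There are at most $n^{re}$ choices of $T$ with $e$ edges. For each, there are at most $(n+1)^{re}$ choices of $\psi$, at most $(n+1)^{re}$ choices of $S$ with $|S|\le v$, and at most $n^2$ choices of $(u,u')$. For $|S|>v$ the sum in b) is empty. The total failure probability is thus $\sum_{e\ge1}n^{O(e)}2^{-qe}=n^{-\omega(1)}$. \qed

\section{Proofs of the Theorems}
\label{apx:proofs}

\subsection{Proof of Theorem \ref{thm:blocks}}

{\bf Theorem} \ref{thm:blocks}: \textit{\TheoremFour}

\noindent{\bf Proof:} Fix an outcome $G$ satisfying Lemma~\ref{lem:good}, and fix an admissible $H$. The rest of the argument is deterministic. Choose $\sigma\in(0,\theta/3]$ so that
\begin{equation}\label{eq:sigma}
2^\Delta(3\sigma/\theta)^\theta\le1/4.
\end{equation}
Until Step 7, fix $s_1,\ldots,s_k\ge\sigma n$. All estimates are uniform in $G$, $H$, and these values.

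\medskip
\noindent{\bf Step 1: Light and heavy pairs.}
In this proof, $C$ always denotes a connected subset of $H$. For $R\subseteq B(C)$ and an allocation $\psi$ of $R$, let
\[
w(C,\psi)=\sum_{\varphi\supseteq\psi}w(C,\varphi).
\]
Call the pair $(C,R)$ \textit{light} if $|R|-1\le\delta e(C)/8$, and \textit{heavy} otherwise.

Let $(C,R)$ be light. For $u\in R$ and any block $y$, there are at most $n^{|R|-1}$ allocations $\psi$ of $R$ with $\psi(u)=y$. Lemma~\ref{lem:good}a) gives
\begin{equation}\label{eq:light}
\sum_{\psi:\,\psi(u)=y}|w(C,\psi)|\le\sigma^{-v(C)}n^{-1-\delta e(C)/8},
\qquad
\sum_\psi|w(C,\psi)|\le\sigma^{-v(C)}n^{-\delta e(C)/8}.
\end{equation}
The second bound also holds for $R=\emptyset$, by Lemma~\ref{lem:good}b). By (\ref{eq:animals}), for every constant $c\ge1$ and every block $u$,
\begin{equation}\label{eq:lightsum}
\sum_{C:\,u\in B(C)}c^{v(C)}n^{-\delta e(C)/8}=o(1).
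\end{equation}

A heavy pair with $|R|=j$ has $j\ge2$ and $e(C)<8j/\delta$. By (\ref{eq:animals}) there is a constant $K\ge1$ such that, for all $u$ and $j$,
\begin{equation}\label{eq:K}
\sum_{\substack{(C,R)\text{ heavy}\\u\in B(C),\ |R|=j}}(4/\sigma)^{v(C)}8^{e(C)}\le K^j.
\end{equation}
Set
\[
L=\lceil4/\delta\rceil,\qquad K_1=LK^{2L},\qquad
\eta=\min\Big\{\frac\gamma3,\ \frac1{18K^3K_1}\Big\}.
\]

\medskip
\noindent{\bf Step 2: The total weight of heavy pairs.}
For $Y\subseteq\B$, define
\[
W(Y)=\sum_{(C,R)\text{ heavy}}2^{v(C)}\sum_{\psi:\,\psi(R)=Y}|w(C,\psi)|.
\]
Apply Lemma~\ref{lem:good}c) with one prescribed block, and sum (\ref{eq:K}) over the at most $n$ choices of that block. For every $y$ and $j$ we obtain
\begin{equation}\label{eq:Wone}
\sum_{Y\ni y,\ |Y|=j}W(Y)\le K^j.
\end{equation}
We also claim that, for fixed $\zeta_0\in(0,1)$ and large $n$, all $S$ with $|S|\le\zeta_0n$ and all $2\le i\le j$ satisfy
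\begin{equation}\label{eq:Wtwo}
\sum_{|Y|=j,\ |Y\cap S|=i}W(Y)\le K^j|S|\,\zeta_0^{\,i/(2D)}.
\end{equation}
There are at most $2^{v(C)}$ subsets of $R$. By (\ref{eq:K}), it therefore suffices to show, for each $I\subseteq B(C)$ of size $i$, that
\begin{equation}\label{eq:inS}
\sum_{\varphi:\,\varphi(I)\subseteq S}|\xi(\varphi C)|\le8^{e(C)}n^{v(C)-1}|S|\,\zeta_0^{\,i/(2D)}.
\end{equation}

If $i\ge2D$, Lemma~\ref{lem:scatter} gives a scattered $I'\subseteq I$ with $|I'|-1\ge i/(2D)$. Summing Lemma~\ref{lem:good}c) over the at most $|S|^{|I'|}$ allocations of $I'$ into $S$ proves (\ref{eq:inS}).

If $i<2D$, keep only the constraints on two blocks $u,u'\in I$. Since $|\xi_f|\le2+\xi_f$, the left side of (\ref{eq:inS}) is at most
\[
\sum_{T\subseteq C}2^{e(C)-e(T)}\sum_{\varphi:\,\varphi(u),\varphi(u')\in S}\xi(\varphi T),
\]
where $\varphi$ still ranges over allocations of $B(C)$. For $T=\emptyset$, the inner sum is at most $|S|^2n^{v(C)-2}$. For $T\ne\emptyset$, put $V=B(T)\cup\{u,u'\}$. Every allocation of $V$ has the same number of extensions to $B(C)$, and this number is at most $n^{v(C)-|V|}$. Lemma~\ref{lem:good}d) thus bounds the inner sum by $|S|n^{v(C)-1-\delta/4}$. For large $n$ the total is at most $3^{e(C)}n^{v(C)-1}|S|\zeta_0$, which proves (\ref{eq:inS}).

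\medskip
\noindent{\bf Step 3: Choosing an element of $S$.}
Let $Q(y,z)=W(\{y,z\})$ for $y\ne z$, and $Q(y,y)=0$. This matrix is symmetric and nonnegative, and its row sums are at most $K^2$. For $S\subseteq\B$, define
\[
g_S(z)=\begin{cases}3/\eta&z\in S,\\ \eta&z\notin S,\end{cases}
\qquad
h_S(y)=\sum_{\substack{Y\ni y\\(Y\setminus\{y\})\cap S\ne\emptyset}}W(Y)\prod_{z\in Y\setminus\{y\}}g_S(z).
\]
We claim that there is a constant $\zeta>0$ such that every nonempty $S$ with $|S|\le\zeta n$ contains a block $x$ with
\begin{equation}\label{eq:root}
\sum_{l=0}^{L-1}(Q^lh_S)(x)\le\eta/6.
\end{equation}

For $i=1,2$, let
\[
\Phi_i(S)=\sum_{Y:\,|Y\cap S|\ge i}|Y|\,W(Y)\prod_{z\in Y}g_S(z).
\]
Put $\tau=\eta^4/84$ and $\kappa=\tau\eta^2/(12K_1^2)$. Since $K\eta\le1/2$, we have $\sum_jj(K\eta)^j\le2$. By (\ref{eq:Wtwo}), if the constant $\zeta_0$ is small enough, every $S$ with $|S|\le\zeta_0n$ satisfies
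\[
\Phi_2(S)\le2|S|\sum_{i\ge2}\big(3\eta^{-2}\zeta_0^{1/(2D)}\big)^i\le\kappa|S|.
\]
Using (\ref{eq:Wone}) for the sets that meet $S$ exactly once, we also get
\[
\Phi_1(S)\le\kappa|S|+3\eta^{-2}|S|\sum_jj(K\eta)^j\le7\eta^{-2}|S|.
\]

Take $\zeta=\tau\zeta_0/K_1$ and let $|S|\le\zeta n$. The function $F=\sum_{l<L}Q^l\mathbf 1_S$ satisfies $\mathbf 1_S\le F\le K_1$ and $\sum_yF(y)\le K_1|S|$. Hence $S^+=\{y:F(y)\ge\tau\}$ contains $S$ and has size at most $K_1|S|/\tau\le\zeta_0n$. Because $\eta\le g_S\le g_{S^+}$,
\[
\sum_yh_S(y)\le\Phi_1(S)/\eta,
\qquad
\sum_{y\in S^+}h_S(y)\le\Phi_2(S^+)/\eta.
\]
By the symmetry of $Q$,
\[
\sum_{x\in S}\sum_{l<L}(Q^lh_S)(x)=\sum_yF(y)h_S(y)
\le\frac{\tau\Phi_1(S)+K_1\Phi_2(S^+)}\eta
\le\Big(\frac{7\tau}{\eta^3}+\frac{K_1^2\kappa}{\tau\eta}\Big)|S|=\frac\eta6|S|.
\]
Averaging over $x\in S$ proves (\ref{eq:root}).

\medskip
\noindent{\bf Step 4: Two recursions.}
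For a function $f$ on subsets of $\B$ and a block $z$, define
\[
(O_zf)(S)=f(S\setminus\{z\})-f(S\cup\{z\}),\qquad E_zf=O_zf-f.
\]
Operators for different blocks commute. By inclusion--exclusion, applying $\prod_{z\in Y}O_z$ to $a(A,\cdot)$ and evaluating at $S$ gives the total weight of the pairs $(T,\varphi)$ with $B(T)\subseteq A$ whose image contains $S\setminus Y$ and avoids $Y$. Moreover,
\[
(E_zf)(S)=\begin{cases}-f(S\cup\{z\})&z\notin S,\\ f(S\setminus\{z\})-2f(S)&z\in S.\end{cases}
\]
Suppose that $|f(S')|\le c\,\eta^{|S'|}$ for all $S'$. It follows that, for $y\in S\cap Y$,
\begin{equation}\label{eq:operators}
\Big|\Big(O_y\prod_{z\in Y\setminus\{y\}}E_z\,f\Big)(S)\Big|
\le c\,\eta^{|S|}\,\frac2\eta\prod_{z\in Y\setminus\{y\}}g_S(z).
\end{equation}

For $u\in A$, split the sum defining $\Xi(A)$ according to the component $C$ that meets $u$, if there is one. The other components use blocks of $A\setminus B(C)$, and their image avoids that of $C$. Inclusion--exclusion gives
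\begin{equation}\label{eq:guest}
\Xi(A)-\Xi(A\setminus\{u\})
=\sum_{C:\,u\in B(C)\subseteq A}\ \sum_{R\subseteq B(C)}(-1)^{|R|}\sum_\psi w(C,\psi)\,a\big(A\setminus B(C),\psi(R)\big).
\end{equation}
For $y\in S$, split $a(A,S)$ according to the component $C$ and the block $u\in B(C)$ allocated to $y$. Writing $O_z=1+E_z$ for each other block $z$ in the image of $C$, and expanding, gives
\begin{equation}\label{eq:host}
a(A,S)=\sum_{\substack{C,\,R,\,u\\u\in R\subseteq B(C)\subseteq A}}\ \sum_{\psi:\,\psi(u)=y}w(C,\psi)
\Big(O_y\prod_{z\in\psi(R)\setminus\{y\}}E_z\ a(A\setminus B(C),\cdot)\Big)(S).
\end{equation}
In both identities, $\psi$ ranges over allocations of $R$.

We now prove, by induction on $|A|$, that
\begin{align}
(1-\eta)\,\Xi(A\setminus\{u\})\le\Xi(A)&\le(1+\eta)\,\Xi(A\setminus\{u\})&&\text{for all }u\in A,\label{eq:indone}\\
|a(A,S)|&\le\eta^{|S|}\,\Xi(A)&&\text{for all }S\subseteq\B.\label{eq:indtwo}
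\end{align}
For $A=\emptyset$, we have $\Xi(A)=1$ and $a(A,S)=0$ for nonempty $S$. Assume that both statements hold for all proper subsets of $A$.

\medskip
\noindent{\bf Step 5: The ratio bound.}
In (\ref{eq:guest}), the induction hypothesis gives
\[
|a(A\setminus B(C),\psi(R))|\le\eta^{|R|}2^{v(C)}\,\Xi(A\setminus\{u\}).
\]
Relative to $\Xi(A\setminus\{u\})$, the light pairs contribute $o(1)$ by (\ref{eq:light}) and (\ref{eq:lightsum}). By Lemma~\ref{lem:good}c) with no prescribed block, and by (\ref{eq:K}), the heavy pairs contribute at most
\[
\sum_{j\ge2}(K\eta)^j\le2K^2\eta^2\le\eta/2.
\]
This proves (\ref{eq:indone}). In particular,
\begin{equation}\label{eq:compare}
\Xi(A)\ge2^{-n},\qquad
0<\Xi(A'')\le2^{|A'\setminus A''|}\,\Xi(A')\quad\text{for }A''\subseteq A'\subseteq A.
\end{equation}

\medskip
\noindent{\bf Step 6: The covering bound.}
Statement (\ref{eq:indtwo}) is trivial for $S=\emptyset$. If $|S|>\zeta n$, every $T$ contributing to $a(A,S)$ has at least $\zeta n/r$ edges. There are at most $2^{\Delta n}$ subsets of $H$, so Lemma~\ref{lem:good}b) and (\ref{eq:compare}) give
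\[
|a(A,S)|\le2^{\Delta n}\sigma^{-n}n^{-\delta\zeta n/(4r)}\le(\eta/2)^n\le\eta^{|S|}\,\Xi(A).
\]

Now let $1\le|S|\le\zeta n$. Choose $x\in S$ satisfying (\ref{eq:root}), and put $S_0=S\setminus\{x\}$. A \textit{link} is a triple $\ell=(C,u,u')$ such that $u\ne u'$ and $(C,\{u,u'\})$ is heavy. Write $B_\ell=B(C)$. Let $M_\ell(y,z)=w(C,\psi)$, where $\psi(u)=y$ and $\psi(u')=z$, with value $0$ if there is no such allocation. Then
\begin{equation}\label{eq:links}
\sum_\ell2^{|B_\ell|}|M_\ell(y,z)|=Q(y,z),
\qquad
\sum_\ell2^{|B_\ell|}\|M_\ell\|=O(n^{-\delta/4}).
\end{equation}
The second statement holds because there are $O(n)$ links, each of bounded size, and $\|M_\ell\|=O(n^{-1-\delta/4})$ by Lemma~\ref{lem:good}d).

Take any $A'\subseteq A$ and $y\notin S_0$, and apply (\ref{eq:host}) to $a(A',S_0\cup\{y\})$ at the block $y$. Each set $A'\setminus B(C)$ is a proper subset of $A$. Thus (\ref{eq:operators}) applies with $c=2^{v(C)}\Xi(A')$. Writing $Y=\psi(R)$, we bound the terms in units of $\eta^{|S|}\Xi(A')$.
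\begin{enumerate}[i)]
\item Light pairs contribute $o(1)$. This follows from the first bound in (\ref{eq:light}) and from (\ref{eq:lightsum}), since the factor $n^{-1}$ pays for the choice of $u$.
\item Heavy pairs for which $Y$ meets $S_0$ contribute at most $2h_S(y)/\eta$, since $g_{S_0\cup\{y\}}(z)\le g_S(z)$ for $z\ne y$.
\item Heavy pairs for which $Y$ avoids $S_0$ and $|Y|\ge3$ contribute at most
$(2/\eta)\sum_{j\ge3}K^j\eta^{j-1}\le4K^3\eta$, by (\ref{eq:Wone}).
\item The remaining terms are links with $Y=\{y,z\}$ and $z\notin S_0$. For these,
\[(O_yE_zf)(S_0\cup\{y\})=-f(S_0\cup\{z\})+f(S_0\cup\{y,z\}).\]
The second summand contributes at most $K^2\eta$ in total.
\end{enumerate}
Put $\beta(y)=6K^3\eta+2h_S(y)/\eta$. For large $n$, we have shown that
\begin{equation}\label{eq:move}
\Big|a(A',S_0\cup\{y\})+\sum_{\ell:\,B_\ell\subseteq A'}\ \sum_{z\notin S_0}M_\ell(y,z)\,a(A'\setminus B_\ell,S_0\cup\{z\})\Big|
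\le\beta(y)\,\eta^{|S|}\,\Xi(A').
\end{equation}

Start from $(A',y)=(A,x)$ and substitute (\ref{eq:move}) $L$ times. By (\ref{eq:compare}) and the first statement in (\ref{eq:links}), the errors incurred after $l$ links total at most $(Q^l\beta)(x)\,\eta^{|S|}\Xi(A)$.

The surviving terms are indexed by sequences $\ell_1,\ldots,\ell_L$ of links with disjoint block sets in $A$. Let $P$ be the diagonal projection onto the blocks outside $S_0$. Up to sign, the term of such a sequence is
\[
\sum_{z\notin S_0}(M_{\ell_1}P\cdots M_{\ell_L}P)(x,z)\ a\Big(A\setminus\bigcup_{l=1}^LB_{\ell_l},\ S_0\cup\{z\}\Big).
\]
Here we use that the final value of $a$ does not depend on the intermediate image blocks. The absolute sum of a row of the matrix product is at most $\sqrt n\prod_l\|M_{\ell_l}\|$. The induction hypothesis and (\ref{eq:compare}) now give
\[
\frac{|a(A,S)|}{\eta^{|S|}\,\Xi(A)}
\le\sum_{l=0}^{L-1}(Q^l\beta)(x)+\sqrt n\,\Big(\sum_\ell2^{|B_\ell|}\|M_\ell\|\Big)^L
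\le6K^3K_1\eta+\frac13+O(n^{-1/2}),
\]
where we used (\ref{eq:root}), (\ref{eq:links}), and $L\ge4/\delta$. Since $6K^3K_1\eta\le1/3$, the right side is less than $1$. This proves (\ref{eq:indtwo}) and completes the induction.

\medskip
\noindent{\bf Step 7: Averaging over $s$.}
By (\ref{eq:indone}),
\[
(1-\eta)^n\le\Xi(\B)\le(1+\eta)^n\qquad\text{whenever }\min_is_i\ge\sigma n.
\]
Now let the $s_i$ have the gamma distributions of Section~\ref{sec:expansion}. For $0\le v\le n_i$, we have
\[
\E s_i^{-v}=\frac{(n_i-v)!}{n_i!}\le(3/n_i)^v\le(\sigma n)^{-v}
\]
and
\[
\E\big[s_i^{-v}\,\mathrm I\{s_i<\sigma n\}\big]\le\frac{(\sigma n)^{n_i-v+1}}{n_i!}\le n(\sigma n)^{-v}(3\sigma/\theta)^{\theta n}.
\]
Lemma~\ref{lem:good}b) gives $|\sum_\varphi\xi(\varphi T)|\le(\sigma n)^{v(T)}$ for large $n$, and this also holds for $T=\emptyset$. Summing over $T$ and using (\ref{eq:sigma}), we obtain
\[
\E_s\big[|\Xi(\B)|\,\mathrm I\{\min_is_i<\sigma n\}\big]\le kn4^{-n}.
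\]
The same bound holds for the probability that $\min_is_i<\sigma n$. Hence (\ref{eq:gamma}) yields
\[
\tfrac12(1-\eta)^n\le Z(H)\le2(1+\eta)^n.
\]
The theorem follows because $\eta\le\min\{\gamma/3,1/18\}$. \qed

\subsection{Proof of Theorem \ref{thm:density}}

{\bf Theorem} \ref{thm:density}: \textit{\TheoremOne}

\medskip
\noindent{\bf Proof:} Use $n$ singleton blocks of one type. If $H\in\F(n,\Delta,m)$ and $J\subseteq H$ is connected, then $v(J)-1\ge e(J)/m$, so
\[n^{v(J)-1}p^{e(J)}\ge n^{\varepsilon e(J)}.\]
Thus $H$ is admissible with $\delta=\varepsilon/3$. Its number of embeddings is $n!\,p^{e(H)}Z(H)$, and Theorem~\ref{thm:blocks} applies. \qed

\subsection{Proof of Theorem \ref{thm:constant}}

{\bf Theorem} \ref{thm:constant}: \textit{\TheoremTwo}

\medskip
\noindent{\bf Proof:} Treating the densest parts of $H$ separately is an idea used by \citet{ferber2017}. Here we find those parts first and then move them as blocks.

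\medskip
\noindent{\bf Contracting tight sets.}
For nonempty $U$, let $f(U)=|U|-1-e_H(U)/m\ge0$. With $c=1-\Delta/(rm)\in(0,1)$, the degree bound gives $f(U)\ge c|U|-1$. Thus tight sets have size at most $b=\lfloor1/c\rfloor$. If $U$ and $U'$ intersect, then
\[f(U\cup U')+f(U\cap U')\le f(U)+f(U').\]
Hence the union of intersecting tight sets is tight, and the maximal tight sets are disjoint.

There is a $\delta>0$, depending only on $r,\Delta,m$, such that $f(U)\ge4\delta e_H(U)$ whenever $|U|\ge2$ and $U$ is not tight. Indeed, for $|U|\le2/c$ there are finitely many possible pairs $(|U|,e_H(U))$. For larger $U$, we have $f(U)\ge c|U|/2$ and $e_H(U)\le\Delta|U|/r$.

Take the maximal tight sets and the remaining single vertices as provisional blocks, and write $v_0(J)$ for the number of these met by $J$. Let $H^\circ$ consist of the edges of $H$ that lie inside no provisional block. A connected $J\subseteq H^\circ$ meets at least two provisional blocks, so their union $U$ is not tight. Each provisional block $B$ spans exactly $m(|B|-1)$ edges. Therefore
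\begin{equation}\label{eq:slack}
v_0(J)-1-e(J)/m\ge f(U)\ge4\delta e(J).
\end{equation}

List the isomorphism types that a provisional block can induce as $F_1,\ldots,F_k$, where $F_1$ is a single vertex. This list depends only on $r,\Delta,m$. Fix a vertex order on each $F_i$, and order each block by an isomorphism with its type.

\medskip
\noindent{\bf Making every type common.}
There are at least $\varepsilon n$ singleton blocks. By Lemma~\ref{lem:scatter}, at least $\varepsilon n/D$ of them are at pairwise distance greater than $2d$ in $H^\circ$. Put $\theta=\varepsilon/(4kbD)$. For each $i\ge2$, group some of these singletons into $\lceil\theta n\rceil$ additional blocks, declared to be of type $i$. Call the grouped singletons \textit{marked}. At least $\varepsilon n/2$ singletons remain, so we now have a block system with parameters $b,k,\theta$.

We check that $H^\circ$ is admissible in this system for the probability $p_2=n^{-1/m}$. Let $J\subseteq H^\circ$ be connected in the new system. If $J$ meets no marked vertex, (\ref{eq:slack}) applies directly. Otherwise, let $J_1,J_2,\ldots$ be its components with respect to the provisional blocks. Each $J_l$ meets $\rho_l\ge1$ marked vertices, and $\rho_l-1\le\delta e(J_l)$ by Lemma~\ref{lem:scatter}. Since $J$ meets at least one additional block, (\ref{eq:slack}) gives
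\[
v(J)-1\ge\sum_l\big(v_0(J_l)-\rho_l\big)\ge e(J)/m+3\delta e(J).
\]
This is (\ref{eq:admissible}) for $p_2$.

\medskip
\noindent{\bf Finding the blocks in the host.}
Let $G_1=G_r(n,C_1n^{-1/m})$ and $G_2=G_r(n,p_2)$ be independent, where $C_1\ge1$. With $C=C_1+1$, their union can be coupled as a subhypergraph of $G_r(n,p)$.

We use the standard argument for almost-factors \citep[see][]{rucinski1992}. Janson's inequality \citep[Theorem 2.18]{janson2000} bounds the probability that none of a collection of edge sets is present by $\exp(-\mu^2/\bar\Delta)$. Here $\mu$ is the expected number present, and $\bar\Delta$ is the sum, over ordered intersecting pairs including equal pairs, of the probability that both are present.

Apply this to the copies of $F_i$, $i\ge2$, in a fixed set of at least $\varepsilon n/2$ vertices. A subhypergraph of $F_i$ with $v'$ vertices and $e'\ge1$ edges satisfies $n^{v'}(C_1n^{-1/m})^{e'}\ge C_1n$, by (\ref{eq:density}). Grouping pairs of copies by their common edges gives $\bar\Delta/\mu^2=O(1/(C_1n))$, with an implied constant independent of $C_1$. For large $C_1$, the failure probability is at most $3^{-n}$. So, with high probability, every set of at least $\varepsilon n/2$ vertices contains a copy of each $F_i$ in $G_1$.

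Condition on such a $G_1$. For each vector of type counts that has total size $n$ and at least $\varepsilon n/2$ singletons, greedily partition $[n]$ into ordered blocks with those counts, so that each block of type $i$ carries a copy of $F_i$ in $G_1$. There are at most $(n+1)^k$ vectors. By a union bound, with high probability $G_2$ satisfies Theorem~\ref{thm:blocks} for all these partitions whose type counts are at least $\theta n$.

Given $H$, relabel its vertices so that its block system is the host system with the same counts. Since $Z(H^\circ)>0$, some allocation sends $H^\circ$ into $G_2$. Every allocation sends the remaining edges of $H$ into $G_1$. This embeds $H$. \qed

\subsection{Proof of Theorem \ref{thm:degree}}

{\bf Theorem} \ref{thm:degree}: {\itshape\TheoremThree}

\noindent{\bf Proof:} Under the degree bound, a set of $v\ge r$ vertices spans at most $\min\{\binom vr,\lfloor\Delta v/r\rfloor\}$ edges. Thus $\F(n,\Delta)=\F(n,\Delta,m)$, and {\bf part a)} follows from Theorem~\ref{thm:density}.

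For {\bf part b)}, add isolated vertices until there are $n$ vertices. An isolated vertex lies in no tight set, since deleting it from such a set would violate (\ref{eq:density}). As $m>\Delta/r$, Theorem~\ref{thm:constant} applies.

For {\bf part c)}, let $v$ attain the maximum in (\ref{eq:m}), and put $e=m(v-1)$. Among $r$-graphs with $v$ vertices and $e$ edges, let $F$ minimize the sum of squared degrees. If $\deg x\ge\deg y+2$, then some edge containing $x$ but not $y$ becomes a non-edge when $x$ is replaced by $y$. Making that replacement would decrease the sum. Hence the maximum degree of $F$ is $\lceil re/v\rceil\le\Delta$.

Both families therefore have a member containing $\lfloor(1-\varepsilon)n/v\rfloor$ disjoint copies of $F$. When $p=o(n^{-1/m})$, the expected number of copies of $F$ in $G_r(n,p)$ is at most $n^vp^e=o(n)$. By Markov's inequality, with high probability neither member is present. \qed

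\end{appendices}

\end{document}
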